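\documentclass[a4paper,11pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathscr C_\infty}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\En}{\mathcal E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}

\title[Strong approximation for exclusion processes]{Coupling between independent Brownian motions and exclusion processes on the lattice and on the infinite percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

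\begin{document}

\begin{abstract}
For the symmetric simple exclusion process on $\Z^d$ ($d\ge2$) in equilibrium, we couple the labelled particles with independent Brownian motions so that each particle stays within distance $T^{o(1)}$ of its own Brownian motion during $[0,T]$. The estimate is uniform over any fixed fraction, less than one, of the particles in a ball of polynomial radius. This gives a strong approximation with the optimal exponent in the Kipnis--Varadhan invariance principle. We prove the same result for the stirring process on the supercritical percolation cluster. Thus the exponent $\frac13$ obtained by Gu, Su and Xu for one walk can be replaced by $0$, simultaneously for a positive density of interacting walks. The main step is to show that a particle remains Brownian, with the optimal exponent, after the trajectories of most other particles have been revealed.
\end{abstract}

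\maketitle

\section{Introduction}

\subsection{Strong approximation}
A strong approximation places a process and its Brownian limit on one probability space and bounds the distance between their paths. For sums of i.i.d.\ vectors with exponential moments, the distance up to time $T$ can be made $O(\log T)$, by the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT} and its extension by Zaitsev \cite{Zaitsev}. There are versions for dependent sequences that forget their past quickly enough \cite{BLW,KW}.

Diffusion in a disordered medium is outside this theory, because the particle and the medium retain a long memory of each other. The invariance principle is proved there by the martingale method of Kipnis and Varadhan \cite{KV}, which gives no rate. Biskup \cite[Section~4.4]{Biskup} lists the quantification of this method among the open problems of the subject. This paper treats two basic examples: a medium made of frozen holes, and a medium made of other moving particles.

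\subsection{Random walks on percolation and tagged particles}
Attach independent Poisson clocks of rate one to the edges of a graph. The \emph{stirring particle} $Y^x$ starts at $x$ and crosses every edge that rings while touching its position. Each $Y^x$ is a variable-speed random walk, and $x\mapsto Y^x_t$ is a permutation of the vertices.

Let $\C$ be the infinite cluster of Bernoulli bond percolation $\omega$ on $\Z^d$, with $d\ge2$ and parameter $\mathfrak p\in(\mathfrak p_c,1]$. For almost every $\omega$, a single walk on $\C$ rescales to $\bar\sigma B$, where $B$ is a standard Brownian motion \cite{SS,BB,MP}. Gu, Su and Xu \cite{GSX} obtained a strong approximation with error $T^{1/3+o(1)}$. They bounded the Wasserstein distance between the marginals by $t^{o(1)}$, using the local limit theorem of \cite{DG}, and concatenated optimal couplings. They asked for the optimal rate and suggested a dyadic gluing of the marginals.

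On $\Z^d$, let $\eta_0$ contain each site independently with probability $\rho\in(0,1)$. The sets $\eta_t=\{Y^x_t:x\in\eta_0\}$ form the stationary symmetric simple exclusion process. For $x\in\eta_0$, the \emph{labelled} (or \emph{tagged}) \emph{particle} $X^x$ starts at $x$ and crosses a ringing edge only if the other endpoint is vacant. Unlike $Y^x$, it is not Markovian. For $d\ge2$, the process $X^0$, conditioned on $0\in\eta_0$, rescales to $\sigma B$, where $\sigma^2=\sigma^2(d,\rho)>0$ is the self-diffusion coefficient \cite{KV,Spohn}. In dimension one it is subdiffusive \cite{Arratia}.

Later work established the smoothness of $\sigma^2$ in $\rho$ \cite{LOV}, heat kernel upper bounds \cite{GGM}, and the asymptotic independence of several tagged particles in the diffusive limit \cite{Quastel,Rez}. Couplings of a fixed number of stirring particles with independent walks are classical \cite{DMP}; see also \cite{RV}. Quantitative Gaussian approximations of the density field appear in \cite{GK}. We know of no earlier strong approximation for $X^x$ in $d\ge2$, and of none for a positive density of particles in either model.

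\subsection{Main results}
Give the particle starting at $x$ a \emph{mark} $U_x$, uniform on $[0,1]$ and independent of everything else. The marks play no role in the dynamics. They only select a fraction of the particles.

\begin{theorem}\label{thm.X}
Let $d\ge2$ and $\rho\in(0,1)$. The labelled exclusion process on $\Z^d$ can be constructed together with independent standard Brownian motions $(B^x)_{x\in\Z^d}$, independent of $\eta_0$ and of the marks, such that for all $\kappa<1$, $\delta>0$ and $q<\infty$,
\[
\E\bigg[\bigg(\sup_{x\in\eta_0:\,U_x\le\kappa}\ \sup_{t\ge0}\ \frac{|X^x_t-x-\sigma B^x_t|}{(1+t+|x|)^\delta}\bigg)^{q}\bigg]<\infty .
\]
In particular, almost surely, every particle satisfies $|X^x_t-x-\sigma B^x_t|=O(t^\delta)$ as $t\to\infty$, for every $\delta>0$.
\end{theorem}

\begin{theorem}\label{thm.Y}
Let $d\ge2$ and $\mathfrak p\in(\mathfrak p_c,1]$. The stirring process on $\C$ can be constructed together with independent standard Brownian motions $(B^x)_{x\in\Z^d}$, independent of $\omega$ and of the marks, such that for all $\kappa<1$, $\delta>0$ and $q<\infty$,
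\[
\E\bigg[\bigg(\sup_{x\in\C:\,U_x\le\kappa}\ \sup_{t\ge0}\ \frac{|Y^x_t-x-\bar\sigma B^x_t|}{(1+t+|x|)^\delta}\bigg)^{q}\bigg]<\infty .
\]
\end{theorem}

The sets $\{Y^x_t:U_x\le\kappa\}$ form the exclusion process of density $\kappa$ on $\C$. Theorem~\ref{thm.Y} therefore controls \emph{all} the particles of that process, with stirring labels, at every density less than one. Both theorems are quenched, because the Brownian motions are independent of the initial data.

\begin{corollary}\label{cor}
The following statements hold for the labelled exclusion process, and also for stirring on $\C$ with $(\eta_0,\sigma)$ replaced by $(\C,\bar\sigma)$.
\begin{enumerate}
\item For almost every $\eta_0$, any finite family of particles can be coupled, given $\eta_0$, with independent Brownian motions so that for all $\delta>0$, $q\ge1$ and $T\ge1$,
\[
\E\Big[\sup_{t\le T}|X^x_t-x-\sigma B^x_t|^q\,\Big|\,\eta_0\Big]\le C(\eta_0,x,\delta,q)\,T^{\delta q}.
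\]
\item Almost surely, $\limsup_{t\to\infty}|X^x_t|/\sqrt{2t\log\log t}=\sigma$ for every particle.
\item Fix $a>0$ and $\kappa\in(0,1)$. Let $m_T$ be the largest first coordinate of $(X^x_T-x)/(\sigma\sqrt T)$ among the $N$ particles with $|x|\le T^a$ and $U_x\le\kappa$. Then $\sqrt{2\log N}\,(m_T-b_N)$ converges to the Gumbel law as $T\to\infty$, where $b_N$ is the upper $1/N$-quantile of the standard normal law.
\end{enumerate}
\end{corollary}

For one walk on $\C$, part (1) replaces the rate $T^{1/3+\delta}$ of \cite[Theorem~1.1]{GSX} by $T^\delta$. For the tagged particle it is a quantitative form of the invariance principle from almost every configuration, which was asked about in \cite[Remark~1.10]{KV}; see \cite{GGM}.

\subsection{Ingredients of the coupling}

\emph{Step 1: from marginals to paths.} We show that estimates on the conditional mean and covariance of the increments, at all scales, give a path coupling with error $T^{o(1)}$. This realizes the dyadic gluing suggested in \cite{GSX}, without any Markov assumption. As in Lindeberg's method, we reveal the process one increment at a time and complete it with a Gaussian future. Revealing the increment at time $n$ moves the completed path at time $t$ by about $1/(t-n)$.

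\emph{Step 2: hiding a fraction of the particles.} We construct the Brownian motions one after another, each conditionally on the trajectories already used. Given those trajectories, the remaining particles perform a doubly stochastic random walk in a dynamic environment. A Nash inequality \cite{Nash} shows that its law $p_t$ satisfies $\sum_zp_t(z)^2\le t^{-d/2}$ up to a factor $T^{o(1)}$. The integral of this quantity governs the effect of the conditioning, and it is $T^{o(1)}$ when $d\ge2$.

\emph{Step 3: dependence on the initial configuration.} For the labelled particle we must prove that $\E[X^x_t-x\mid\eta_0]$ is of size $T^{o(1)}$. Following the strategy of Naddaf and Spencer \cite{NS} and Gloria and Otto \cite{GO}, we estimate the effect of a local change, here the addition of one particle. For static media this strategy needs a regularity estimate of Meyers type. In our case the added particle moves, so it sees only time averages of the gradient of the corrector. These averages are controlled by a martingale identity, and a bootstrap then closes.

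\subsection{Outlooks}
We obtain the optimal exponent, but not a logarithmic bound. The restriction $\kappa<1$ in the uniform estimates comes from Step 2, which needs hidden particles, and we do not know whether it can be removed. The labelled process $X^x$ on $\C$, which combines both kinds of disorder, is not covered.

\subsection{Organization of the paper}
Section~\ref{s.pre} contains preliminaries, and Section~\ref{s.path} the coupling of a single path. Sections~\ref{s.stir} and~\ref{s.excl} estimate the conditional marginals in the two models. Section~\ref{s.all} proves the main results.

\section{Preliminaries}\label{s.pre}

\subsection{Notation and conventions}
We write $|\cdot|$ for the Euclidean and Hilbert--Schmidt norms, $\|\cdot\|_q$ for the $L^q$ norm of a random variable, and $\|p\|$ for the $\ell^2$ norm of a function on the lattice. We set $\Lambda(x,R)=\{y:|y-x|_\infty\le R\}$.

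Throughout, $T$ is a large power of $2$. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $D$, its complement has probability at most $C_DT^{-D}$. As in \cite{EKY}, $Z\prec Z'$ means that for every $\eps>0$ we have $Z\le T^\eps Z'$ w.o.p. A quantity is \emph{negligible} if it is $\prec T^{-D}$ for every $D$. Such statements are uniform in sites, times and test functions, and are understood on the event that the sites concerned carry the required particles.

All our variables have moments of every order bounded by powers of $T$. Hence $\prec$ is preserved by maxima and sums of polynomially many terms. Up to negligible errors, it is also preserved by integration over $[0,T]$ and by conditional expectation. For deterministic $a\ge T^{-C}$, the relation $|Z|\prec a$ is equivalent to $\|Z\|_q\le C_{q,\eps}T^\eps a$ for all $q,\eps$.

Fix an integer $J\ge2$, and put $\kappa=1-1/J$ and $L=T^{J+1}$. Until Section~\ref{s.all}, the exclusion process lives on the torus $\Lambda_*=(\Z/2L\Z)^d$, with displacements lifted to $\Z^d$. Stirring is considered both on this torus and on $\C$. In the second case $\Lambda_*=[-L,L)^d\cap\Z^d$, and probabilities include the randomness of $\omega$. Constants may depend on $d,\rho,\mathfrak p,J$.

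\subsection{Known estimates on the cluster}
Let $p^\omega(t,x,y)$ be the heat kernel on $\C$, let $\bar p(t,\cdot)$ be the density of $\bar\sigma B_t$, and let $\theta=\P(0\in\C)$. We use the following form of \cite[Proposition~3.5]{GSX} and \cite[Theorem~1]{DG}. For each $\delta>0$ there are $C,s>0$ and random times $\mathcal T(x)$, with $\P(\mathcal T(x)\ge t)\le C\exp(-t^s/C)$, such that for $x,y\in\C$ and $t>\mathcal T(x)$,
\begin{align}
W_1\big(p^\omega(t,x,\cdot),\bar p(t,\cdot-x)\big)&\le Ct^\delta,\label{e.W1}\\
|p^\omega(t,x,y)-\theta^{-1}\bar p(t,y-x)|&\le Ct^{-\frac d2-\frac12+\delta}\qquad\text{if }|x-y|\le t.\label{e.llt}
\end{align}
Here $W_1$ is the $1$-Wasserstein distance. We also use that a cube of side $\ell$ contains at least $\theta\ell^d/2$ vertices of $\C$, except with probability $Ce^{-c\ell}$ \cite{DS,Pisztora}.

\subsection{Displacement and locality}
\begin{lemma}\label{l.disp}
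Let $Z$ be the labelled or stirring particle that occupies a given site at time $s$. For $0\le s\le t\le T$,
\[
\sup_{r\in[s,t]}|Z_r-Z_s|\prec\sqrt{1+t-s}.
\]
A labelled particle satisfies $\|Z_t-Z_s\|_q\le C_q\sqrt{1+t-s}$, on the torus and on $\Z^d$.
\end{lemma}
\begin{proof}
The number of jumps in unit time is dominated by a Poisson variable, so it suffices to bound $|Z_t-Z_s|$. For stirring particles this follows from the Carne--Varopoulos bound \cite{Davies}, which holds for every $\omega$.

For a labelled particle we use the forward--backward decomposition of \cite{LZ}. Subtracting the integral of the local drift from $Z_t-Z_s$ gives the terminal value $M$ of a martingale with unit jumps of bounded rate. Let $M'$ be the same functional of the time-reversed trajectory. It has the same law as $M$ by reversibility. The two drift integrals are equal, so $Z_t-Z_s=(M-M')/2$, and Burkholder's inequality applies.
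\end{proof}

\begin{lemma}\label{l.loc}
Let $R\ge20$. Consider two labelled exclusion processes on a time interval, with the same initial state and the same clocks in $\Lambda(z,R)$. Suppose that in the first one no stirring or labelled particle moves by more than $R/10$. Then the labelled configurations agree in $\Lambda(z,R/2)$ throughout the interval.
\end{lemma}
\begin{proof}
The occupation of a site of $\Lambda(z,3R/4)$ is found by following a stirring path backwards, and this uses only clocks in $\Lambda(z,R)$. The label at a site of $\Lambda(z,R/2)$ is then found by following a labelled path backwards, using only clocks and occupations in $\Lambda(z,3R/4)$.
\end{proof}

\subsection{A Nash inequality}
Let $\ell$ be a power of $2$, and tile $\Lambda_*$ by \emph{blocks} of side $\ell$. Let $p\ge0$ be a function on a set $\xi$. On each block, let $\hat p$ be the average of $p$ over the points of $\xi$ in that block, or zero if there are none. Put
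\[
\En(p)=\sum_{x,y\in\xi\cap\Lambda_*,\ |x-y|_\infty\le2\ell}(p(x)-p(y))^2 .
\]
If $\xi$ meets every block, Jensen's inequality gives $\sum\hat p\le\ell^d\sum p$, $\|\hat p\|^2\le\ell^d\|p\|^2$, and
\begin{equation}\label{e.hat}
\sum_{z\in\xi\cap\Lambda_*}(p(z)-\hat p(z))^2+\|\nabla\hat p\|^2\le C\ell^d\,\En(p),
\end{equation}
where $\nabla$ is the gradient along all lattice edges of $\Lambda_*$.

For a function $f$ on the torus, let $f_R(x)$ be its average over $\Lambda(x,R)$, where $R\ge1$. If $k(x,z)\ge0$ vanishes for $|x-z|_\infty>R$ and has row and column sums at most one, then
\begin{equation}\label{e.transport}
\|f-f_R\|^2+\sum_{x,z}k(x,z)(f(x)-f(z))^2\le CR^2\|\nabla f\|^2 .
\end{equation}
The bound on the first term is Poincar\'e's inequality. The bound on the second follows from it and from $|f_R(x)-f_R(z)|^2\le CR^{2-d}\sum_{\Lambda(x,3R)}|\nabla f|^2$.

\begin{lemma}\label{l.nash}
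Let $p_n$ be sub-probability measures on sets $\xi_n$, both adapted to a filtration $(\G_n)$. Assume that $\|p_n\|$ is nonincreasing and that $p_n(\Lambda_*^c)$ is negligible for $n\le T$. Suppose that for each small $\eps>0$ there are $\ell\le T^\eps$ and $m\le T^{3\eps}$ such that, w.o.p., $\xi_n$ meets every block and
\[
\E\big[\|p_n\|^2-\|p_{n+m}\|^2\,\big|\,\G_n\big]\ge T^{-C\eps}\En(p_n),
\]
with $C$ independent of $\eps$. Then $\|p_n\|^2\prec(1+n)^{-d/2}$ for $n\le T$.
\end{lemma}
\begin{proof}
Let $\Omega_n\in\G_n$ be the event that the stated properties hold at time $n$ and that $p_n(\Lambda_*^c)\le T^{-d}$. On $\Omega_n$, Poincar\'e's inequality in cubes of dyadic side $r\le L$ and \eqref{e.hat} give
\[
\|p_n\|^2\le C\ell^{2d}\big(r^2\En(p_n)+r^{-d}\big)+T^{-2d}.
\]
Suppose that $\|p_n\|^2\ge v\ge T^{-d/2}$. Choosing $r$ comparable to a large multiple of $\ell^2v^{-1/d}$, we get $\En(p_n)\ge c\ell^{-2d-4}v^{2/d}\|p_n\|^2$. Thus $\|p_n\|^2$ contracts in conditional mean by the factor $1-T^{-C'\eps}v^{2/d}$ over $m$ steps. Iteration and Markov's inequality yield
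\[
\P(\|p_{km}\|^2\ge v)\le v^{-1}\exp(-kT^{-C'\eps}v^{2/d})+\sum_{i<k}\P(\Omega_{im}^c).
\]
Take $v=(T^{(C'+1)\eps}/k)^{d/2}$ and use monotonicity.
\end{proof}

\section{From conditional moments to a coupling of paths}\label{s.path}

In this section $\E_n=\E[\,\cdot\mid\F_n]$. Each $\F_n$ is generated by a random element of a Polish space, so couplings can be glued \cite[Chapter~1]{Villani}.

\begin{proposition}\label{p.path}
Let $(Z_n)_{0\le n\le T}$ be an adapted process in $\R^d$ with $Z_0=0$ and $\|Z_n\|_q\le C_qT$ for all $q$. Suppose that, uniformly in $m<n$,
\begin{gather*}
|Z_n-Z_m|\prec\sqrt{n-m},\qquad |\E_m[Z_n-Z_m]|\prec1,\\
\big|\E_m[(Z_n-Z_m)^{\otimes2}]-(n-m)\Id\big|\prec\sqrt{n-m}.
\end{gather*}
For each $\delta>0$ there is, on an extension of the space, a standard Brownian motion $B$ independent of $\F_0$ such that $\max_n|Z_n-B_n|\le T^\delta$ w.o.p.
\end{proposition}

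\subsection{Perturbations of a Gaussian measure}
Let $\gamma$ be the standard Gaussian measure on $(\R^d)^{k+1}$, with coordinates $\beta=(\beta_0,\dots,\beta_k)$. Let $\Phi_{v,H}$ be the density of $\mathcal N(v,\Id+H)$ with respect to $\gamma$. Part (2) below is a coordinatewise version of the transport inequalities of \cite{Peyre,Ledoux}.

\begin{lemma}\label{l.gauss}
For $q\ge2$ there are $c_q,C_q>0$, independent of $k$, with the following properties.
\begin{enumerate}
\item If $|v|+|H|\le c_q$, then
\[
\big\|\Phi_{v,H}-1-v\cdot\beta-\tfrac12(H+v^{\otimes2}):(\beta^{\otimes2}-\Id)\big\|_q\le C_q\big(|v|^3+|v||H|+|H|^2\big).
\]
\item Let $f$ be a mixture of such densities, and let $f_j$ be the density of its marginal on $(\beta_j,\dots,\beta_k)$. There is a coupling $(\beta,\beta')$ of $\gamma$ and $f\gamma$, not depending on $q$, with $\|\beta_j-\beta_j'\|_q\le C_q\|f_j-1\|_{L^q(\gamma)}$ for every $j$.
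\end{enumerate}
\end{lemma}
\begin{proof}
(1) The Wiener chaos expansion of $\Phi_{v,H}$ is
\[
\sum_{i,j\ge0}\frac{I_{i+2j}(v^{\otimes i}\otimes H^{\otimes j})}{i!\,j!\,2^j},
\]
where $I_m$ is the multiple integral of order $m$. By hypercontractivity and $(i+2j)!\le3^{i+2j}i!\,j!^2$, the term $(i,j)$ has $L^q$ norm at most $(3q)^{(i+2j)/2}|v|^i|H|^j$. Sum over $i+2j\ge3$.

(2) Let $O^j_s$ be the Ornstein--Uhlenbeck semigroup in $\beta_j$, and put $V_j=\int_0^\infty\nabla_jO^j_sf_j\dd s$. Mehler's formula gives $\|V_j\|_q\le\frac\pi2\|f_j-1\|_q$. With $f_{k+1}=1$, every test function $F$ satisfies
\[
\int F\,(f-1)\dd\gamma=\sum_j\int F\,(f_j-f_{j+1})\dd\gamma=\sum_j\int\nabla_jF\cdot V_j\dd\gamma .
\]
So the measures $(1-s+sf)\gamma$, $s\in[0,1]$, solve the continuity equation with the smooth velocity $V/(1-s+sf)$. They are therefore transported by its flow \cite[Proposition~8.1.8]{AGS}. Let $\beta'$ be the image of $\beta$ at time one. Minkowski's inequality gives
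\[
\|\beta_j-\beta_j'\|_q\le\|V_j\|_q\int_0^1(1-s)^{\frac1q-1}\dd s=q\|V_j\|_q.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p.path}}
\emph{Step 1: normalization.} Assume $\delta<1$. Let $K$ be a power of $2$ comparable to $T^{\delta/10}$, and let $N=T/K^4$. Put $M_n=K^{-2}(\E_{nK^4}Z_T-\E_0Z_T)$, so that $|K^2M_n-Z_{nK^4}|\prec1$. From now on, write $\F_n$ for $\F_{nK^4}$. For intervals $I=[a,b]\subset[n,N]$ with integer endpoints, set
\[
z_n=M_{n+1}-M_n,\qquad\Sigma_n(I)=\E_n[(M_b-M_a)^{\otimes2}],\qquad\Delta_n(I)=\Sigma_{n+1}(I)-\Sigma_n(I),
\]
the last one when $a>n$. The matrix $\Sigma_n(I)$ is additive in $I$, and
\begin{equation}\label{e.ident}
\E_nz_n=0,\qquad\E_nz_n^{\otimes2}=\Sigma_n([n,n+1]),\qquad\E_n\Delta_n(I)=0 .
\end{equation}
The hypotheses give $|z_n|\prec1$ and $|\Sigma_n(I)-|I|\Id|\prec K^{-2}|I|^{1/2}$. By Burkholder's inequality,
\begin{equation}\label{e.qv}
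\sum_n|\Delta_n(I)|^2\prec|I| .
\end{equation}
Moreover, w.o.p., for all $n$ and $I$,
\begin{equation}\label{e.sure}
|z_{n-1}|\le K,\qquad\big|\Sigma_n(I)-|I|\Id\big|\le K^{-1}|I|^{1/2}.
\end{equation}
From the first $n$ at which \eqref{e.sure} fails onwards, replace $z_{n-1}$ by $0$ and $\Sigma_n(I)$ by $|I|\Id$, and redefine $M$ and $\Delta$ accordingly. W.o.p.\ this changes nothing. Now \eqref{e.sure} always holds, additivity and \eqref{e.qv} persist, and \eqref{e.ident} holds up to negligible errors.

\emph{Step 2: Gaussian completions.} Let $\mathcal P_n$ be the partition of $[n,N]$ into maximal dyadic intervals $I$ with $1\le|I|\le\max(1,\operatorname{dist}(n,I))$. Its first interval is $[n,n+1]$. The others form a family $\mathcal P_n'$ of intervals $I_i=[t_{i-1},t_i]$, $1\le i\le k$, where $t_0=n+1$. With $d_i=t_i-n$, maximality gives
\[
d_{i-1}/3\le|I_i|\le d_{i-1}.
\]
One obtains $\mathcal P_{n+1}$ from $\mathcal P_n'$ by halving the intervals with $2\le|I_i|=d_{i-1}$. Each dyadic interval is halved at most once as $n$ increases.

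Given $\F_n$, define a Gaussian path $W_n$ on $[n,N]$ as follows. Its initial value has law $\mathcal N(M_n,K^4\Id)$. Its increments over the intervals $I\in\mathcal P_n$ are independent of this value and of each other, with laws $\mathcal N(0,\Sigma_n(I))$. Inside each interval, it is the linear interpolation plus an independent standard Brownian bridge. Given $\F_{n+1}$, define $W_n'$ on $[n+1,N]$ in the same way, from $M_{n+1}$, $\Sigma_{n+1}$ and the partition $\mathcal P_n'$. We shall couple
\[
B,\ W_0,\ W_0',\ W_1,\ W_1',\ \dots,\ W_N
\]
in this order. Given $\F_0$, build $W_0$ from a Brownian motion $B$ by keeping its bridges, multiplying its increments by $(\Sigma_0(I)/|I|)^{1/2}$, and adding the initial value. Then $|W_0(t)-B_t|\prec K^2$. At the other end, $|W_t(t)-M_t|\prec K^2$ for each integer $t$.

\emph{Step 3: revealing one increment.} For $t\ge n+1$ put
\[
a_n(t)=\frac1{t-n}+\sum_{I\in\mathcal P_n'}\frac{|\Delta_n(I)|}{|I|+t-n}.
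\]
We claim that $W_n$ and $W_n'$ can be coupled so that
\begin{equation}\label{e.step}
|W_n'(t)-W_n(t)|\prec K^7\,\E_na_n(t).
\end{equation}

Condition on $\F_n$. Let $w_j=W_n(t_j)-M_n$ and $w_j'=W_n'(t_j)-M_n$. The covariance $S_j=K^4\Id+\Sigma_n([n,t_j])$ of $w_j$ is comparable to $s_j\Id$, where $s_j=K^4+d_j$. With $S_{k+1}^{-1}=0$, we can write
\begin{equation}\label{e.inv}
w_j=S_j\sum_{i\ge j}(S_i^{-1}-S_{i+1}^{-1})^{1/2}\beta_i ,
\end{equation}
where $\beta$ has law $\gamma$. Define $\beta'$ from $w'$ by the same formula, and let $f$ be its density given $\F_n$.

The vector $(\beta_j,\dots,\beta_k)$ is an invertible linear image of $(w_j,w_{j+1}-w_j,\dots,w_k-w_{k-1})$. Normalize the components of the latter by their covariances. In these coordinates $f_j=\E_n\Phi_{v,H}$, where $v=(S_j^{-1/2}z_n,0,\dots,0)$ and $H$ is block diagonal with blocks
\[
S_j^{-1/2}\big(\Delta_n([n+1,t_j])-\Sigma_n([n,n+1])\big)S_j^{-1/2},\qquad\Sigma_n(I_i)^{-1/2}\Delta_n(I_i)\Sigma_n(I_i)^{-1/2}\quad(i>j).
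\]
By \eqref{e.sure} and the geometric growth of the $d_i$,
\[
|v|\le CKs_j^{-1/2}\le CK^{-1},\qquad|H|\le CK^{-1}d_j^{-1/2},\qquad|H|\le Ca_n(t_j).
\]
By \eqref{e.ident}, $\E_nv$ and $\E_n[H+v^{\otimes2}]$ are negligible. Since $a_n(t_j)\ge1/d_j$, Lemma~\ref{l.gauss}(1) gives, for each $q$,
\[
\|f_j-1\|_{L^q(\gamma)}\prec K^3d_j^{-1/2}\,\E_na_n(t_j).
\]

Couple $\beta$ and $\beta'$ by Lemma~\ref{l.gauss}(2), and use the same bridges for both paths. Then sample the data generating $\F_{n+1}$ from their conditional law given $\F_n$ and $w'$. By \eqref{e.inv} and the monotonicity of $a_n$,
\[
|w_j'-w_j|\prec s_j\sum_{i\ge j}s_i^{-1/2}K^3d_i^{-1/2}\,\E_na_n(t_i)\le CK^7\,\E_na_n(t_j).
\]
Linear interpolation gives \eqref{e.step}, because $a_n(t_{j-1})\le2a_n(t_j)$.

\emph{Step 4: refining the partition.} Condition on $\F_{n+1}$, and consider an interval $I=I'\cup I''$ that is halved. Write $\Sigma=\Sigma_{n+1}(I)$ and $\Sigma'=\Sigma_{n+1}(I')$. Given the increment $\zeta$ over $I$, the increment over $I'$ has law $\mathcal N(\zeta/2,|I|\Id/4)$ for $W_n'$, and law
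\[
\mathcal N(\Sigma'\Sigma^{-1}\zeta,\ \Sigma'-\Sigma'\Sigma^{-1}\Sigma')
\]
for $W_{n+1}$. Realize both with the same standard Gaussian vector, and keep the other nodes and the bridges on $I'$ and $I''$. By \eqref{e.sure}, the coefficients differ by a relative error $O(|I|^{-1/2})$. So the path moves by $\prec1$ on $I$, and is unchanged elsewhere. Each time belongs to $O(\log T)$ dyadic intervals, so these changes sum to $\prec1$.

\emph{Step 5: summation.} Fix $t$ and a dyadic length $\lambda$. Each $\mathcal P_n'$ contains at most three intervals of length $\lambda$, and they are within distance $3\lambda$ of $n$. Summing over these intervals, Cauchy--Schwarz and \eqref{e.qv} give
\[
\bigg(\sum_{n<t}\sum_{I}\frac{|\Delta_n(I)|}{\lambda+t-n}\bigg)^2\le C\log T\sum_{I\text{ dyadic},\,|I|=\lambda}\frac{\sum_n|\Delta_n(I)|^2}{\lambda+\operatorname{dist}(t,I)}\prec1 .
\]
Hence $\sum_{n<t}a_n(t)\prec1$. The dual form of Doob's inequality, $\|\sum\E_na_n\|_q\le q\|\sum a_n\|_q$, gives $\sum_{n<t}\E_na_n(t)\prec1$. Gluing the couplings, we obtain $\max_t|M_t-B_t|\prec K^7$ over integer $t\le N$. The Brownian motion $K^2B_{\cdot/K^4}$ therefore approximates $Z$ with error $\prec K^9$, the fluctuations between multiples of $K^4$ being $\prec K^2$. \qed

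\section{Conditional marginals for the stirring process}\label{s.stir}

The graph is now the torus or $\C$. Let $\xi_0$ be a set of \emph{hidden} particles, determined by the initial data. Assume that it contains an i.i.d.\ Bernoulli subset of the vertices with fixed positive density. Let $\xi_t=\{Y^x_t:x\in\xi_0\}$. Let $\G_t$ be generated by the initial data, including $\omega$, and by the trajectories up to time $t$ of all the other particles.

Given $\G_\infty$, the edges with both endpoints in $\xi_t$ still ring at rate one. A hidden particle is therefore a Markov chain, with doubly stochastic, $\G_t$-measurable kernels $Q_{s,t}$ from $\xi_s$ to $\xi_t$. A measure $p_t=p_sQ_{s,t}$ is permuted when a revealed particle jumps, and follows the heat equation on $\xi_t$ otherwise. In particular,
\begin{equation}\label{e.diss}
\frac{\mathrm d}{\mathrm dt}\|p_t\|^2=-2\sum_{\text{edges }\{z,z'\}\subset\xi_t}(p_t(z)-p_t(z'))^2 .
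\end{equation}
On $\C$ we only consider starting points $x\in\Lambda(0,L/2)$.

\begin{lemma}\label{l.spreadY}
For $0\le s\le t\le T$ and $x\in\xi_s$, we have $\|Q_{s,t}(x,\cdot)\|^2\prec(1+t-s)^{-d/2}$.
\end{lemma}
\begin{proof}
We check the hypotheses of Lemma~\ref{l.nash}, with $\ell$ comparable to $T^\eps$ and $m=\ell^2+1$. Bernoulli sets remain Bernoulli under stirring, so w.o.p.\ every block contains a hidden particle. The mass outside $\Lambda_*$ is negligible by Lemma~\ref{l.disp}. To lighten notation, we prove the dissipation bound from time $0$, conditionally on $\G_0$.

Let $y,y'\in\xi_0\cap\Lambda_*$ be distinct, with $|y-y'|_\infty\le2\ell$. Until they become adjacent in the graph, $Y^y$ and $Y^{y'}$ move as independent walks. Two independent walks are at the same site at time $\ell^2$ with probability $p^\omega(2\ell^2,y,y')$. This is at least $c\ell^{-d}$, w.o.p.\ by \eqref{e.llt}, and the same bound is classical on the torus. The walks must be adjacent before they meet, and adjacent particles stay in place for a unit of time with probability at least $e^{-4d}$. Thus
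\begin{equation}\label{e.meet}
\E\Big[\int_0^m\one\{Y^y_r\sim Y^{y'}_r\}\dd r\,\Big|\,\G_0\Big]\ge c\ell^{-d}.
\end{equation}
Double stochasticity gives
\[
\sum_{y\in\xi_0}\E\big[(p_r(Y^y_r)-p_0(y))^2\,\big|\,\G_r\big]=\|p_0\|^2-\|p_r\|^2 .
\]
On the event $\{Y^y_r\sim Y^{y'}_r\}$, bound $(p_0(y)-p_0(y'))^2$ by three times
\[
(p_r(Y^y_r)-p_0(y))^2+(p_r(Y^{y'}_r)-p_0(y'))^2+(p_r(Y^y_r)-p_r(Y^{y'}_r))^2 .
\]
Sum over the pairs, integrate in $r$, and use \eqref{e.diss} and \eqref{e.meet}. We obtain
\[
c\ell^{-d}\En(p_0)\le C\ell^dm\,\E\big[\|p_0\|^2-\|p_m\|^2\,\big|\,\G_0\big].\qedhere
\]
\end{proof}

\begin{proposition}\label{p.Y}
On $\C$, for every $1$-Lipschitz function $\phi$ on $\R^d$, all $0\le s\le t\le T$ and $x\in\xi_s$,
\[
\big|Q_{s,t}\phi(x)-\E\phi(x+\bar\sigma B_{t-s})\big|\prec1 .
\]
\end{proposition}
\begin{proof}
Let $u_r(z)=\sum_yp^\omega(r,z,y)\phi(y)$. We always have $|u_r-\phi|\le2dr$. Together with \eqref{e.W1}, this gives $|u_r(z)-\E\phi(z+\bar\sigma B_r)|\prec1$ for $r\le T$ and $z\in\C\cap\Lambda_*$. In particular $|u_r(z)-u_r(z')|\prec1$ for neighbours in this set.

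Put $p_r=Q_{s,r}(x,\cdot)$. The process $\sum_zp_r(z)u_{t-r}(z)$, $r\in[s,t]$, is a $(\G_r)$-martingale of finite variation, going from $u_{t-s}(x)$ to $Q_{s,t}\phi(x)$. It jumps by $p_{r-}(z)(u_{t-r}(z')-u_{t-r}(z))$ when an edge between a hidden site $z$ and a revealed site $z'$ rings. The mass of $p_r$ outside $\Lambda(0,3L/4)$ is negligible. So the jumps are $\prec1$, and the predictable bracket is
\[
\prec1+\int_s^t\|p_r\|^2\dd r\prec1,
\]
by Lemma~\ref{l.spreadY} and $d\ge2$. The Burkholder--Rosenthal inequality concludes the proof.
\end{proof}

\section{Conditional marginals for labelled particles}\label{s.excl}

We work on the torus. Given a deterministic set of sites, call a labelled particle \emph{revealed} if it starts in this set and has mark at most $\kappa$. The other particles are \emph{hidden}, and $\xi_t$ is the set of their positions. All estimates are uniform in the chosen set.

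\subsection{A hidden random walk}
The trajectory of $\eta_t$ determines the motion of all labels. To leave them some randomness, we conceal part of the clocks. The idea of exchanging labels with the help of vacancies is classical \cite{Spohn,Quastel}.

Let $\ell$ be a power of $2$ comparable to $(\log T)^{2/(2d-1)}$. Then $\ell^d/\log T\to\infty$, while $\ell^{d-1}+\ell\log\ell=o(\log T)$. Hence, at any given time, w.o.p.\ the configuration is \emph{good}: every block contains two vacancies and a hidden particle. A \emph{word} is a finite sequence of edges, which are rung in order.

\begin{lemma}\label{l.word}
Let $x\ne x'$ be occupied sites of a good configuration with $|x-x'|_\infty\le2\ell$. There is a word of length at most $C\ell$ in $\Lambda(x,C\ell)$ that exchanges the labelled particles at $x$ and $x'$, fixes all other labelled particles, and has trivial stirring permutation.
\end{lemma}
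\begin{proof}
Call the two particles $a$ and $b$. Ringing the edges of a path in order carries a vacancy from one end to the other, without affecting sites off the path. Since $d\ge2$, avoiding three given sites lengthens a shortest path by a bounded amount. So we can bring a vacancy next to $a$, and then move $a$ towards $b$ with a bounded number of rings per step, until they are adjacent. Next we bring two vacancies to the other corners of a unit square containing $a$ and $b$. This defines a word $w$ of length at most $C\ell$.

Number the corners $1,2,3,4$ cyclically, with $a$ at $1$ and $b$ at $2$. The word
\[
\{4,1\},\ \{3,4\},\ \{1,2\},\ \{2,3\},\ \{1,2\},\ \{3,4\}
\]
exchanges $a$ and $b$ and has trivial stirring permutation. Finally apply $w$ in reverse. Each ring is an involution, so this undoes every other effect of $w$.
\end{proof}

For each unit interval $[n,n+1]$, tile the torus by \emph{cells} of side $C_0\ell$, translated by an independent uniform shift. Here $C_0$ is a large power of $2$. A cell is \emph{isolated} if no edge leaving it rings during the interval. The \emph{record} of the interval consists of:
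\begin{itemize}
\item the shift, and the clocks of all edges that are not inside isolated cells;
\item for each isolated cell, its stirring permutation over the interval and the final positions of its revealed particles.
\end{itemize}
Let $\G_n$ be generated by the initial data and the records up to time $n$. It determines $\eta_n$, $\xi_n$, all $Y^y_n$, and the positions of the revealed particles at time $n$.

The next record and the next bijection $\xi_n\to\xi_{n+1}$ depend only on these positions, on $\xi_n$, and on fresh randomness. Given $\G_\infty$, the bijections are therefore independent. Thus, at integer times, a hidden particle is a Markov chain with doubly stochastic, $\G_n$-measurable kernels $Q_{m,n}$.

We write $\E_\eta$ for the expectation given $\eta_0=\eta$.

\begin{lemma}\label{l.overlap}
In a good configuration, the following hold with deterministic factors $T^{o(1)}$.
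\begin{enumerate}
\item For every $\G_n$-measurable function $p$ on $\xi_n$,
\[
\En(p)\le T^{o(1)}\,\E\big[\|p\|^2-\|pQ_{n,n+1}\|^2\,\big|\,\G_n\big].
\]
\item For neighbours $x,x'\in\eta$, every function $f$, and all real numbers $c,c'$,
\[
(c-c')^2\le T^{o(1)}\Big(\E_\eta\big[(f(X^x_1,\eta_1)-c)^2\big]+\E_\eta\big[(f(X^{x'}_1,\eta_1)-c')^2\big]\Big).
\]
\end{enumerate}
Consequently, $\|Q_{m,n}(x,\cdot)\|^2\prec(1+n-m)^{-d/2}$ for $0\le m\le n\le T$.
\end{lemma}
\begin{proof}
Take $x,x'$ and the word from Lemma~\ref{l.word}, and let $k$ be its length. Let $\mathsf S$ be the set of edges touching a vertex used by the word. Consider two events on the unit interval. In both, $\mathsf S$ lies inside an isolated cell. In $E_0$, no edge of $\mathsf S$ rings. In $E_1$, the rings in $\mathsf S$ spell exactly the word. Then
\[
\P(E_0)\ge c\,e^{-C\ell^{d-1}}=T^{-o(1)},\qquad\P(E_1)=\P(E_0)/k!=T^{-o(1)}.
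\]
The shift and the remaining clocks have the same conditional law on the two events. For equal values of these, the two events produce the same final occupation. The particle from $x$ ends at $x'$ on $E_1$, and the particle from $x'$ stays there on $E_0$. Thus the law of $(X^x_1,\eta_1)$ given $E_1$ equals that of $(X^{x'}_1,\eta_1)$ given $E_0$. This proves (2).

If both particles are hidden, the two events also produce the same record. For $Q=Q_{n,n+1}$, we then have
\[
Q(x,x')\,Q(x',x')\ge\P(E_0\mid\G_{n+1})^2/k!\,.
\]
By Jensen's inequality, the conditional mean of the left side given $\G_n$ is at least $T^{-o(1)}$. Now (1) follows from the identity
\[
\|p\|^2-\|pQ\|^2=\frac12\sum_{x,x',z}Q(x,z)Q(x',z)(p(x)-p(x'))^2 .
\]
The last assertion follows from (1) and Lemma~\ref{l.nash}.
\end{proof}

\subsection{Dependence on the initial configuration}
For a $1$-Lipschitz function $\phi$ on the torus and $x\in\eta$, put
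\[
u_t(x,\eta)=\E_\eta\phi(X^x_t),\qquad\bar u_t(x)=\E[\phi(X^x_t)\mid x\in\eta_0],\qquad\psi_t=u_t-\bar u_t .
\]
By translation invariance, $\bar u_t$ is $1$-Lipschitz. By Lemma~\ref{l.disp}, $|\bar u_t-\bar u_s|\le C\sqrt{1+|t-s|}$. We also have $|u_t-u_s|\le2d|t-s|$, and hence $|\psi_t|\le4dt$.

\begin{proposition}\label{p.key}
Uniformly in $\phi$, $x$ and $t\le T$, we have $|\psi_t(x,\eta_0)|\prec1$.
\end{proposition}

\begin{proof}
Suppose that $|\psi_t(x,\eta_0)|\prec A$ uniformly, where $A=T^\alpha$ and $\alpha\in(0,1]$. We prove the same bound with $A^{19/20}$. Iterating from $\alpha=1$ then gives the result.

In this proof no particle is revealed, so $\xi_n=\eta_n$. We write $\eta=\eta_0$. By stationarity and Lemma~\ref{l.disp}, along any labelled or stirring particle $Z$ of the process,
\begin{equation}\label{e.incr}
|u_{t-s'}(Z_{s'},\eta_{s'})-u_{t-s}(Z_s,\eta_s)|\prec\sqrt{s'-s}+A\qquad(s\le s'\le t).
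\end{equation}

\emph{Step 1: adding a particle.} Let $\Lambda$ be a cube of radius $r\in[1,\sqrt T]$. We first estimate the centred variable
\[
F(\eta)=|\Lambda|^{-1}\sum_{x\in\Lambda\cap\eta}\psi_t(x,\eta).
\]
Reveal the sites of $\eta$ in a fixed order. The martingale difference of $F$ at $y$ is
\[
\frac{\one_{y\in\eta}-\rho}{1-\rho}\ \E\big[\one_{y\notin\eta}\,(F(\eta\cup\{y\})-F(\eta))\,\big|\,\text{earlier sites}\big].
\]
Burkholder's inequality and Stein's inequality for conditional expectations \cite{Stein} therefore give
\begin{equation}\label{e.ES}
\|F\|_q\le C_q\Big\|\Big(\sum_{y\notin\eta}(F(\eta\cup\{y\})-F(\eta))^2\Big)^{1/2}\Big\|_q .
\end{equation}

For $y\notin\eta$, the process $\eta^y_s=\eta_s\cup\{Y^y_s\}$ is the exclusion process started from $\eta\cup\{y\}$. Its law has bounded density with respect to the stationary one, so our w.o.p.\ statements apply to it. For $s\le t$ and $z\in\eta_s$ adjacent to $Y^y_s$, set
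\[
g^y_s(z)=u_{t-s}(z,\eta^y_s)-u_{t-s}(Y^y_s,\eta^y_s),
\]
and set $g^y_s(z)=0$ in all other cases. Note that $|g^y_s(z)|\prec A$.

For $x\in\eta$, the pair $(X^x_s,\eta^y_s)$ has the transitions of a labelled particle in $\eta^y$, with one addition: when the edge $\{X^x_s,Y^y_s\}$ rings, $X^x$ crosses it and $\eta^y$ is unchanged. Dynkin's formula gives
\[
u_t(x,\eta\cup\{y\})-u_t(x,\eta)=\E_\eta\int_0^tg^y_s(X^x_s)\dd s .
\]
Let $p_0=|\Lambda|^{-1}\one_{\Lambda\cap\eta}$ and $p_n=p_0Q_{0,n}$. For $s\in(n,n+1)$, let $p_s$ be $p_n$ transported along the labelled trajectories. Conditioning on $\G_n$ and on the clocks in $(n,s]$, we get
\begin{equation}\label{e.D}
\begin{gathered}
F(\eta\cup\{y\})-F(\eta)=|\Lambda|^{-1}\one_{y\in\Lambda}\,\psi_t(y,\eta\cup\{y\})+\mathcal D^y,\\
\mathcal D^y=\E_\eta\int_0^t\sum_zp_s(z)g^y_s(z)\dd s .
\end{gathered}
\end{equation}
The first term contributes $\prec A^2r^{-2}$ to the sum in \eqref{e.ES}.

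Let $b^y_s=\sum_zg^y_s(z)$. This is the drift of $u_{t-s}(Y^y_s,\eta^y_s)$, because a stirring particle has the transitions of a labelled one, together with exchanges with occupied neighbours. Let $\F_s$ be the full past at time $s$. For an interval $I=[s,s']$, \eqref{e.incr} gives
\begin{equation}\label{e.drift}
\Big|\E\Big[\int_Ib^y\,\Big|\,\F_s\Big]\Big|\prec\sqrt{|I|}+A .
\end{equation}
Put $e_n=\En(p_n)+T^{-10}$. By Lemma~\ref{l.overlap}, the bound $\|p_n\|^2\le\|p_0\|^2\le r^{-d}$, and $d\ge2$, we have for dyadic $S\in[2,T/2]$
\begin{equation}\label{e.energy}
\E_\eta\|p_S\|^2+\E_\eta\sum_{n=S/2}^{2S}e_n\prec(r^2+S)^{-1}.
\end{equation}

\emph{Step 2: the gradient seen by the added particle.} We claim that
\begin{equation}\label{e.avg}
\E_\eta\int_S^{2S}\sum_zg^y_s(z)^2\dd s\prec S\gamma_S^2,\qquad\text{where }\gamma_S^2=A+A^2S^{-1/2}.
\end{equation}
For $v\in\eta^y_s$ and $s\le t$, let
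\[
G_s(v)=\sum_{z\in\eta^y_s,\ z\sim v}\big(u_{t-s}(z,\eta^y_s)-u_{t-s}(v,\eta^y_s)\big)^2,
\]
and let $G_s=0$ for $s>t$. The integrand in \eqref{e.avg} is $G_s(Y^y_s)$. We have $G_s\prec A^2$, and $G_s\le C$ when $s>t-1$.

Along each labelled particle of $\eta^y$, the function $u_{t-s}$ defines a martingale. By \eqref{e.incr}, its increment between times $S$ and $(2S+1)\wedge t$ has second moment $\prec S+A^2$ under $\E_\eta$. Apply Lemma~\ref{l.overlap}(2) with $f=u_{t-s-1}$. It bounds $G_s(v)$, up to $T^{o(1)}$, by the conditional variances over $[s,s+1]$ of the martingales of the particles at and next to $v$. Sum over the particles that can visit $\Lambda'=\Lambda(y,T^\eps\sqrt S)$, using Lemma~\ref{l.disp}. This gives
\[
\E_\eta\int_S^{2S}\sum_{v\in\Lambda'\cap\eta^y_s}G_s(v)^2\dd s\prec T^{d\eps}A^2S^{d/2}(S+A^2).
\]

Now apply Lemma~\ref{l.spreadY} to the stirring process with hidden set $\eta^y$. Let $\pi_s$ be the resulting conditional law of $Y^y_s$. The conditioning determines $G_s$. For $s\in[S,2S]$ we have $\|\pi_s\|^2\prec S^{-d/2}$, and the mass of $\pi_s$ outside $\Lambda'$ is negligible. By Cauchy--Schwarz, and since $\eps$ is arbitrary,
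\[
\E_\eta\int_S^{2S}G_s(Y^y_s)\dd s\prec\big(S^{1-d/2}\big)^{1/2}\big(A^2S^{d/2}(S+A^2)\big)^{1/2}\le S\gamma_S^2 .
\]

\emph{Step 3: summation over scales.} Set $P^y_n=\hat p_n(Y^y_n)$. Below, sums over $y$ run over the vacancies of $\eta$. We first show that, for $m<n$,
\begin{equation}\label{e.P}
\sum_y(P^y_n-P^y_m)^2\prec(n-m)\,e_m .
\end{equation}
By Lemma~\ref{l.disp}, \eqref{e.hat} and \eqref{e.transport}, we have $\sum_y(\hat p_m(Y^y_n)-\hat p_m(Y^y_m))^2\prec(n-m)e_m$. The same tools and Jensen's inequality give
\[
\sum_{z\in\eta_n}(p_n(z)-\hat p_m(z))^2\le\sum_{x,z}Q_{m,n}(x,z)(p_m(x)-\hat p_m(z))^2\prec(n-m)\,e_m .
\]
Since $\hat p_m$ is constant on blocks, $\|\hat p_n-\hat p_m\|^2$ is at most $\ell^d$ times the left side. This proves \eqref{e.P}. In the same way, for $s\in[n,n+1)$,
\begin{equation}\label{e.P0}
\sum_y\sum_{z\in\eta_s,\ z\sim Y^y_s}(p_s(z)-P^y_n)^2\prec e_n ,
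\end{equation}
because the labelled particle at $z$ was within distance $\prec1$ of $Y^y_n$ at time $n$.

Split the integral defining $\mathcal D^y$ into $[0,2]$ and dyadic windows $[S,2S]$. The first part has squared $\ell^2$ norm in $y$ at most $\prec A^2\|p_0\|^2\le A^2r^{-2}$. On $[S,2S]$ we use the decomposition underlying Young's integral \cite{Young}:
\begin{equation}\label{e.young}
\begin{aligned}
\int_S^{2S}\sum_zp_s(z)g^y_s(z)\dd s={}&P^y_S\int_S^{2S}b^y+\sum_\tau\sum_m(P^y_{m+\tau}-P^y_m)\int_{m+\tau}^{m+2\tau}b^y\\
&+\int_S^{2S}\sum_z\big(p_s(z)-P^y_{\lfloor s\rfloor}\big)g^y_s(z)\dd s .
\end{aligned}
\end{equation}
Here $\tau$ runs over the powers of $2$ in $[1,S/2]$, and $m$ over $2\tau\Z\cap[S,2S)$. For each term we bound the squared $\ell^2$ norm in $y$ of its $\E_\eta$-expectation. In the first two terms, we may replace each integral by its conditional expectation at its left endpoint. We use Cauchy--Schwarz in the form
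\[
\sum_y\Big(\E_\eta\sum_i\alpha^y_i\beta^y_i\Big)^2\le\Big(\E_\eta\sum_{y,i}(\alpha^y_i)^2\Big)\max_y\E_\eta\sum_i(\beta^y_i)^2 .
\]

By \eqref{e.drift} and \eqref{e.energy}, the first term of \eqref{e.young} contributes $\prec(S+A^2)/(r^2+S)$. By \eqref{e.P0}, \eqref{e.energy} and \eqref{e.avg}, the last term contributes $\prec S\gamma_S^2/(r^2+S)$.

For the middle term, fix $\tau$. Compare both $P^y_{m+\tau}$ and $P^y_m$ with $P^y_{m'}$ using \eqref{e.P}, and average over the integers $m'\in(m-\tau,m]$. This gives
\[
\sum_m\sum_y(P^y_{m+\tau}-P^y_m)^2\prec\sum_{n=S/2}^{2S}e_n .
\]
The sum over $m$ of the squared conditional expectations of the integrals can be bounded in two ways. Its $\E_\eta$-expectation is $\prec(S/\tau)(\tau+A^2)$ by \eqref{e.drift}, and $\prec\tau S\gamma_S^2$ by \eqref{e.avg}. The smaller of these is at most $S(1+A\gamma_S)$. So this term contributes $\prec S(1+A\gamma_S)/(r^2+S)$.

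Now $\gamma_S^2\le2A\gamma_S\le2A^{3/2}+2A^2S^{-1/4}$ and $S^{3/4}/(r^2+S)\le r^{-1/2}$. There are $O(\log^2T)$ terms in total, so
\[
\sum_y(\mathcal D^y)^2\prec A^{3/2}+A^2r^{-1/2}.
\]
By \eqref{e.ES} and \eqref{e.D},
\begin{equation}\label{e.F}
|F|\prec A^{3/4}+Ar^{-1/4}.
\end{equation}

\emph{Step 4: from averages to point values.} Take integers $S$ and $r$ comparable to $A^{1/2}$ and $A^{1/5}$. We may assume $t>2S$, since otherwise $|\psi_t|\le CS$. Let now $p_n=Q_{0,n}(x,\cdot)$. For $n\in[S,2S]$, the Markov property gives
\[
\psi_t(x,\eta)=\E_\eta\sum_{z\in\eta_n}p_n(z)\,\psi_{t-n}(z,\eta_n)+O(S).
\]
Replace $p_n$ by the moving average $(\hat p_n)_r$. The sum becomes a combination of variables of the form $F(\eta_n)$, with nonnegative weights of total mass at most $\ell^d$. So it obeys \eqref{e.F}.

Both $p_n$ and $(\hat p_n)_r$ have negligible mass outside $\Lambda(x,T^\eps\sqrt S)$. By \eqref{e.hat}, \eqref{e.transport} and Cauchy--Schwarz, the replacement changes the sum by $\prec1+ArS^{d/4}\En(p_n)^{1/2}$. Lemma~\ref{l.overlap} gives $\E_\eta\sum_{n=S}^{2S}\En(p_n)\prec S^{-d/2}$. Averaging over $n$, we conclude that
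\[
|\psi_t(x,\eta)|\prec S+ArS^{-1/2}+A^{3/4}+Ar^{-1/4}\le CA^{19/20}.\qedhere
\]
\end{proof}

\begin{corollary}\label{c.var}
Given $0\in\eta_0$, the variable $X^0_t$ is centred, and $|\E[(X^0_t)^{\otimes2}]-\sigma^2t\,\Id|\prec\sqrt t$ for $1\le t\le T$.
\end{corollary}
\begin{proof}
By the lattice symmetries, the mean vanishes and the covariance on $\Z^d$ is of the form $v(t)\Id$. By Lemmas~\ref{l.disp} and~\ref{l.loc}, the covariance on the torus differs from it by a negligible amount for $t\le T$.

Given a large $t$, choose $T\in[2t,4t)$. Apply Proposition~\ref{p.key} to Lipschitz functions that agree with the coordinates on $\Lambda(0,L/2)$. On the torus this gives $\|\E[X^0_t\mid\eta_0]\|_2\le C_\eps t^\eps$. The environment seen from the particle is stationary, so the Markov property and Cauchy--Schwarz yield
\[
|v(2t)-2v(t)|\le C_\eps t^{1/2+\eps}.
\]
By the central limit theorem \cite{KV} and the moment bound of Lemma~\ref{l.disp}, $v(t)/t\to\sigma^2$. Summing along the times $2^kt$ gives $|v(t)-\sigma^2t|\le C_\eps t^{1/2+\eps}$.
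\end{proof}

\subsection{Conditioning on the records}
\begin{proposition}\label{p.X}
For every $1$-Lipschitz $\phi$, all integers $0\le m\le n\le T$ and $x\in\xi_m$,
\[
|Q_{m,n}\phi(x)-\bar u_{n-m}(x)|\prec1 .
\]
\end{proposition}
\begin{proof}
Fix $\eps>0$ and $N=\lceil T^\eps\rceil$. We prove by induction on $i$ that the left side is $\prec N$ when $n-m\le N^i$. This suffices, because $\lceil1/\eps\rceil$ steps reach $T$. The case $i=0$ follows from Lemma~\ref{l.disp}.

Let $\tau=N^i<T$ and $n-m\le N\tau$. Set $t_k=\min(m+k\tau,n)$, $\phi_k=\bar u_{n-t_k}$ and $p_k=Q_{m,t_k}(x,\cdot)$. Each $\phi_k$ is $1$-Lipschitz, and
\[
Q_{m,n}\phi(x)-\phi_0(x)=\sum_{k:\,t_k<n}\ \sum_vp_k(v)\big(Q_{t_k,t_{k+1}}\phi_{k+1}(v)-\phi_k(v)\big).
\]
Let $\mathcal H_k$ be generated by the full past at time $t_k$ and by all the shifts. Put
\[
h_k(v)=\E[Q_{t_k,t_{k+1}}\phi_{k+1}(v)\mid\mathcal H_k],\qquad\zeta_k(v)=Q_{t_k,t_{k+1}}\phi_{k+1}(v)-h_k(v).
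\]
The shifts are independent of the dynamics. So $h_k(v)$ is the expectation of $\phi_{k+1}$ after time $t_{k+1}-t_k$, for a labelled particle started from $(v,\eta_{t_k})$. Writing $\phi_{k+1}=u_{n-t_{k+1}}-\psi_{n-t_{k+1}}$ and using Proposition~\ref{p.key} twice, we get $|h_k(v)-\phi_k(v)|\prec1$. These differences contribute $\prec N$ in total. By the induction hypothesis, $|\zeta_k(v)|\prec N$. It remains to show that
\begin{equation}\label{e.zeta}
\Big|\sum_k\sum_vp_k(v)\zeta_k(v)\Big|\prec N .
\end{equation}

Let $\eps'>0$ be small, and let $R$ be a power of $2$ comparable to $T^{\eps'}\sqrt\tau$. Recompute $Q_{t_k,t_{k+1}}\phi_{k+1}(v)$ after erasing the clocks outside $\Lambda(v,R)$ during $[t_k,t_{k+1}]$. By Lemmas~\ref{l.disp} and~\ref{l.loc}, w.o.p.\ the labelled configurations in $\Lambda(v,R/2)$ are unchanged.

A row of a one-step kernel at a site of an isolated cell depends only on the initial state and the record of that cell. At any other site, it is the point mass at the position actually reached. Hence the rows at sites of $\Lambda(v,R/4)$ are unchanged. The chain started at $v$ leaves this cube with negligible conditional probability. So erasing the clocks changes $\zeta_k(v)$ by a negligible amount.

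Truncate the modified variable at $\pm T^{\eps'}N$ and recentre it given $\mathcal H_k$. The result $\tilde\zeta_k(v)$ still differs negligibly from $\zeta_k(v)$. Given $\mathcal H_k$, it is centred, bounded by $2T^{\eps'}N$, and depends only on the clocks in $\Lambda(v,R)$. Split the sites into $CR^d$ classes of conditionally independent variables. As in \cite{Janson}, the inequalities of H\"older and Hoeffding give, for all real $\lambda$,
\[
\E\Big[\exp\Big(\lambda\sum_vp_k(v)\tilde\zeta_k(v)\Big)\,\Big|\,\mathcal H_k\Big]\le\exp\big(C\lambda^2R^dT^{2\eps'}N^2\|p_k\|^2\big).
\]
By Lemma~\ref{l.overlap} and $d\ge2$,
\[
\sum_{k\ge1:\,t_k<n}R^d\|p_k\|^2\prec T^{d\eps'}\sum_{k=1}^Nk^{-d/2}\prec T^{d\eps'}.
\]
The associated exponential supermartingale shows that the terms $k\ge1$ in \eqref{e.zeta} sum to $\prec T^{(1+d/2)\eps'}N$. The term $k=0$ is $\prec N$. Since $\eps'$ is arbitrary, \eqref{e.zeta} follows.
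\end{proof}

\section{Coupling of all the particles}\label{s.all}

We treat the two models together, in the notation of the labelled process. For stirring on $\C$, replace $(X,\sigma)$ by $(Y,\bar\sigma)$.

\subsection{Coupling in finite horizon}
\begin{proposition}\label{p.finite}
Fix $J\ge2$. The process on $[0,T]$, in infinite volume, can be coupled with independent Brownian motions $(B^x)_{x\in\Z^d}$, independent of the initial data, so that w.o.p.
\[
\sup_{t\le T}|X^x_t-x-\sigma B^x_t|\le T^{1/J}
\]
for all particles with $|x|\le T^J$ and $U_x\le1-1/J$.
\end{proposition}
\begin{proof}
In the labelled case, run the processes on the torus and on $\Z^d$ with the same initial data and clocks in $\Lambda(0,L/2)$, and independently elsewhere. By Lemmas~\ref{l.disp} and~\ref{l.loc}, the trajectories concerned agree w.o.p. So we may work on the torus.

Enumerate the sites with $|x|\le T^J$ as $x_1,x_2,\dots$. Call a site \emph{selected} if it initially carries a particle with mark at most $\kappa=1-1/J$. At stage $i$, reveal the particles starting from the selected sites among $x_1,\dots,x_{i-1}$. Let $\G^i$ be the corresponding $\sigma$-field $\G_T$ from Section~\ref{s.stir} or~\ref{s.excl}; in the labelled case, use the same shifts at every stage. Then $\G^i\subset\G^{i+1}$. If $x_i$ is selected, $\G^{i+1}$ also determines the positions of its particle at integer times.

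Condition on $x_i$ being selected, an initial event whose probability is bounded below. We apply Proposition~\ref{p.path} to
\[
Z_n=\sigma^{-1}(X^{x_i}_n-x_i),\qquad\F_n=\G^i\vee\sigma(Z_0,\dots,Z_n).
\]
Its first hypothesis is Lemma~\ref{l.disp}. Given $\F_m$, the law of $X^{x_i}_n$ is $Q_{m,n}(z,\cdot)$ with $z=X^{x_i}_m$.

For a fixed site $z$, put $R=T^\eps\sqrt{n-m}$. On $\Lambda(z,R)$, the coordinates of $v\mapsto v-z$ and of $v\mapsto(v-z)^{\otimes2}/R$ are $C$-Lipschitz. Extend them to $C$-Lipschitz functions everywhere. By Lemma~\ref{l.disp}, the values outside $\Lambda(z,R)$ have a negligible effect. Apply Proposition~\ref{p.Y} in the stirring case, and Proposition~\ref{p.X} and Corollary~\ref{c.var} in the labelled case, with a union bound over $z$. The conditional mean of $Z_n-Z_m$ is $\prec1$, and its conditional second moment differs from $(n-m)\Id$ by $\prec R$. Since $\eps$ is arbitrary, all the hypotheses hold, uniformly in $i$.

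Proposition~\ref{p.path} with $\delta=1/(2J)$ now gives a Brownian motion $B^{x_i}$ independent of $\G^i$. We sample it from its conditional law given $\F_T$, using a fresh independent random variable. If $x_i$ is not selected, we sample it independently of everything.

The earlier Brownian motions are functions of $\G^i$ and of the earlier fresh variables. Hence $B^{x_i}$ is independent of them and of the initial data, jointly. Complete the family with independent Brownian motions at the remaining sites. The fluctuations within unit time intervals are $\prec1$, and a union bound over $i$ finishes the proof.
\end{proof}

\subsection{Coupling in infinite horizon}
\begin{proof}[Proof of Theorems~\ref{thm.X} and~\ref{thm.Y}]
For each $J$, the failure probability in Proposition~\ref{p.finite} is at most $T^{-J}$ for all large $T$. So we can choose $J(k)\to\infty$ slowly enough that this holds with $T=2^k$ and $J=J(k)$, for all $k\ge k_0$.

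The configuration with its marks is stationary in time, because the dynamics permutes i.i.d.\ marks independently of their values. As in \cite{GSX}, we concatenate couplings over geometrically growing intervals. On $[0,2^{k_0}]$ we use independent Brownian motions. On $[2^k,2^{k+1}]$ we use the coupling of Proposition~\ref{p.finite}, conditioned on the current marked configuration. Each particle receives the Brownian increments attached to its position at time $2^k$, and indices $x$ without a particle receive independent increments.

Given the past, these increments are independent Brownian motions. By the Markov property, the particle system has the correct law. Hence this defines a coupling with the required independence.

Fix $\kappa<1$, $\delta>0$ and $q\ge1$. Let $D_k(x)$ be the largest discrepancy accumulated by the particle $x$ during $[2^k,2^{k+1}]$, set to zero unless the particle exists and $U_x\le\kappa$. Counting jumps gives $\|D_k(x)\|_{2q}\le C2^k$.

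Let $k$ be large and $J=J(k)$. If $|x|>2^{k(J-1)}$, this crude bound is at most $C|x|^\delta$. If $|x|\le2^{k(J-1)}$, then at time $2^k$ the particle is within distance $2^{kJ}$ of the origin, except with probability $Ce^{-2^k}$. Therefore
\[
\|D_k(x)\|_q\le2^{k/J}+C2^k\big(2^{-kJ}+e^{-2^k}\big)^{1/(2q)}\le C2^{k\delta}.
\]
Summing over the intervals, we obtain for all $k\ge0$ and $x$
\[
\Big\|\one\{U_x\le\kappa\}\sup_{t\le2^k}|X^x_t-x-\sigma B^x_t|\Big\|_q\le C(2^k+|x|)^{2\delta}.
\]
Divide by $(2^k+|x|)^{3\delta}$, take $q$-th powers, and sum over $k$ and $x$. The sum converges when $q\delta>d$. This proves the moment bounds of both theorems, with $3\delta$ in place of $\delta$. Every mark is almost surely less than one, which gives the last assertion of Theorem~\ref{thm.X}.
\end{proof}

\subsection{Applications}
\begin{proof}[Proof of Corollary~\ref{cor}]
For (1), condition the coupling on $\eta_0$ and on the event that the marks of the chosen particles are at most $\frac12$. Given $\eta_0$, this event has positive probability, and it changes neither the law of the particles nor that of the Brownian motions. For (2), use the law of the iterated logarithm for $B^x$.

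For (3), the theorems show that $m_T$ differs from the maximum of $N$ independent standard normal variables by $O(T^{-1/4})$, almost surely. Since $N\to\infty$ and $\log N=O(\log T)$, the classical limit theorem for Gaussian maxima applies.
\end{proof}

\end{document}
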